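\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\qu}{{\bf H}}
\newcommand{\V}{{\cal V}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Str}{{\rm Str}}
\newcommand{\coker}{{\rm coker\,}}
\newcommand{\proof}{\noindent\textbf{Proof\ }}
\newcommand{\proofof}[1]{\noindent\textbf{Proof of #1\ }}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\title{Instantons, the $\mu$-invariant and Rokhlin's theorem for Lipschitz 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that an integral homology 3-sphere which bounds a Lipschitz homology 4-ball has $\mu$-invariant zero. It follows that Rokhlin's signature theorem holds for every closed Lipschitz 4-manifold which is smoothable off a closed set of zero 2-dimensional Hausdorff measure. No Dirac operator is available on such manifolds. Its place is taken by a counter-term built from the charge one instantons on the cylinder, which we evaluate in terms of Casson's invariant and the Floer complex.
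\end{abstract}

\setlength{\parskip}{6pt plus3pt minus3pt}

\section{Introduction}

Casson's invariant of an integral homology 3-sphere (ZHS) counts irreducible $SU(2)$-representations of the fundamental group. Its best known applications rest on the fact that it reduces mod 2 to Rokhlin's $\mu$-invariant \cite{AM}. Taubes \cite{T2} recast the count in gauge theory, where up to sign it is half the Euler characteristic of Floer's groups \cite{F}. For larger structure groups the count needs counter-terms at the reducibles \cite{BH,BZ}. Lim \cite{L1} obtained an integer for $SU(3)$ by cancelling the spectral flow of a twisted signature operator against that of a twisted Dirac operator. In his construction, as in abelian Seiberg-Witten theory \cite{L2}, the $\mu$-invariant appears as the parity of a counter-term attached to the trivial connection. The reason is the index theorem for the Dirac operator.

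The two operators thus have different roles. Flat connections and instantons are governed by the signature operator. That $\mu$ is an invariant of homology cobordism is a form of Rokhlin's theorem, and belongs to the Dirac operator. In this article we ask whether the second operator is really needed.

\subsection{Rokhlin's theorem in the Lipschitz category}

The question has a precise form. A \textit{Lipschitz manifold} is one with an atlas whose transition maps are bi-Lipschitz. Sullivan \cite{S1} showed that in dimensions other than 4 every topological manifold has such an atlas. A Lipschitz manifold has a signature operator \cite{Te}, and in dimension 4 it has a Yang-Mills theory, developed by Donaldson-Sullivan \cite{DS}. It is not known to have a Dirac operator. Sullivan \cite{S2} has raised the problem of whether Rokhlin's theorem survives at this level of regularity. For topological manifolds it does not: every ZHS bounds a contractible topological 4-manifold, and every closed connected 4-manifold is smoothable off one point \cite{FQ}.

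Donaldson-Sullivan found 4-manifolds with no Lipschitz structure, but their obstruction comes from definite intersection forms and does not see $\mu$. Nor does Fr\o yshov's $h$-invariant, which extends that obstruction to homology spheres: $\Sigma(2,3,7)$ has $h=0$ and $\mu=1$ \cite{Fr}. Our results (Theorems~\ref{main} and \ref{closed}) are as follows.

\textit{A ZHS which bounds a Lipschitz homology 4-ball has $\mu=0$. A closed oriented Lipschitz 4-manifold which has a compatible smooth structure off a closed set of zero 2-dimensional Hausdorff measure has zero Kirby-Siebenmann invariant. If it is spin, its signature is divisible by 16.}

Thus none of Freedman's contractible manifolds with $\mu$-invariant one boundary has a Lipschitz structure. We do not settle Sullivan's problem for arbitrary closed manifolds. Our argument needs the smooth part to carry the second homology, and the hypothesis on Hausdorff measure is there to guarantee this.

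\subsection{A counter-term from instantons}

Here is the idea. Let $W$ be a Lipschitz homology cobordism from $Y$ to $S^3$. The moduli space $M$ of charge one instantons on $W$ is 5-dimensional, and after perturbation it is \textit{smooth} although $W$ is not. If $W$ were smooth, the concentrated instantons would form a collar on a copy of $W$, as in Donaldson's theorem \cite{D1}. In general a slice across the concentrated end is a smooth spin 4-manifold $N$ with the same boundary as $W$. An integrality argument shows that $\mu(Y)=0$ provided one Pontryagin number $\nu(W)$ of $N$ vanishes.

For smooth $W$ this number vanishes by the signature theorem. For Lipschitz $W$ we compute it from the other boundary faces of $M$. One face consists of the instantons on $\R\times Y$, and contributes a counter-term $r(Y)$. The others consist of broken trajectories. Neither contribution is a topological invariant. However Floer's surgery triangle and Fr\o yshov's nilpotency theorem determine $r(Y)$ in terms of Casson's invariant and a trace on the Floer complex (Theorem~\ref{casson}). With this formula the two contributions cancel.

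In \S\ref{basics} we recall the Floer complex and set up the moduli spaces over Lipschitz cobordisms. \S\ref{definition} defines $r(Y)$, proves the boundary formula for $M$ and states the main theorems. \S\ref{proof-main} contains their proofs. Spin structures and signs are treated in \S\ref{orient}.

\section{Instantons on smooth and Lipschitz cobordisms}\label{basics}

\textbf{Standing Convention} \textit{$Y$ and $Y'$ are oriented integral homology 3-spheres with fixed Riemannian metrics and framings $\varphi$, $\varphi'$. The structure group is $SU(2)$, the trivial connection is $\theta$, and Floer groups have rational coefficients.}

\subsection{The Floer complex}

We use instanton Floer theory as developed in \cite{D3,ME}; see also \cite{Fr,DM}. Fix a small holonomy perturbation of the Chern-Simons function, vanishing on reducible connections and near $\theta$. We choose it so that the critical points are non-degenerate and all spaces of non-constant trajectories are regular. On $S^3$ we take the round metric and no perturbation.

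The Floer complex $(C(Y),d)$ is spanned by the irreducible critical points $\alpha$, graded mod 8 by the dimension of the space of trajectories from $\alpha$ to $\theta$. Its homology is $I(Y)$. Write $\Mb(a,b)$ for the space of possibly broken trajectories from $a$ to $b$ modulo translation. If $a$ or $b$ is irreducible and the dimension is at most 4, this is a compact oriented manifold with corners. Counting the points of $\Mb(\alpha,\theta)$ and $\Mb(\theta,\alpha)$ gives
\[
\delta_1\colon C_1(Y)\to\Q,\qquad \delta_2\colon\Q\to C_4(Y).
\]
We also write $\delta_2$ for the chain $\delta_2(1)$.

Choose a frame at a base point $y$ for each irreducible critical point. Parallel transport along $\R\times\{y\}$ defines maps $\Mb(\alpha,\beta)\to SO(3)\subset SU(3)$, which multiply on the faces $\Mb(\alpha,\gamma)\times\Mb(\gamma,\beta)$. The group $SU(3)$ is 2-connected. So by induction on dimension we can deform these maps, keeping them multiplicative, to maps $H_{\alpha\beta}$ which are identically 1 in dimensions $\le2$. On a 3-dimensional space $H_{\alpha\beta}$ then has a degree in $H_3(SU(3))=\Z$, and we put
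\[
\langle v\alpha,\beta\rangle=\tfrac12\deg H_{\alpha\beta}.
\]
The factor is chosen so that $SO(3)$ itself counts once. This is the holonomy form of the map of Donaldson and Furuta \cite[\S7.3]{D3}. We use $SU(3)$ only to remove the obstruction in $\pi_1(SO(3))$.

The boundary relations of the moduli spaces say that the first matrix below is a differential on $C(Y)\oplus C(Y)\oplus\Q$:
\begin{equation}\label{matrices}
\tilde d=\begin{pmatrix}d&0&0\\ v&-d&\delta_2\\ \delta_1&0&0\end{pmatrix},
\qquad
\tilde\lambda=\begin{pmatrix}\lambda&0&0\\ \psi&\lambda&\Delta_2\\ \Delta_1&0&1\end{pmatrix}.
\end{equation}
We follow the notation of Daemi-Scaduto \cite{DSc}. A smooth cobordism $W\colon Y\to Y'$ with $H_1=0$ and $b^+=0$ gives a chain map $\tilde\lambda$. Here $\lambda,\Delta_1,\Delta_2$ count isolated instantons, $\psi$ is half the degree of the holonomy along a path in $W$, and the entry 1 counts $\theta$. Using primes for the operators on $Y'$, we have in particular
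\begin{align}
vd-dv&=-\delta_2\delta_1,\label{rel1}\\
\delta_1'\lambda&=\delta_1+\Delta_1d,\qquad \lambda\delta_2=\delta_2'-d'\Delta_2,\label{rel2}\\
v'\lambda+\delta_2'\Delta_1&=\lambda v+\Delta_2\delta_1+d'\psi+\psi d.\label{rel3}
\end{align}
The same holds when an end carries a non-trivial admissible bundle, except that this end has no summand $\Q$. Up to chain homotopy these maps are independent of the metric and compose as matrices.

We shall need two theorems. Let $Y'$ be $(-1)$-surgery on a knot in $Y$, with trace $W$. Let $Y_0$ be the $0$-surgery with its non-trivial admissible bundle.

\begin{itemize}
\item[(A)] (Floer; see \cite{BD,Sc}.) The surgery cobordisms induce an exact sequence
\[
\cdots\to I(Y_0)\stackrel{F}{\longrightarrow}I(Y)\stackrel{\lambda}{\longrightarrow}I(Y')\stackrel{G}{\longrightarrow}I(Y_0)\to\cdots.
\]
The composite cobordism from $Y_0$ to $Y'$ contains a sphere of square $-1$ on which $w_2$ of the bundle is non-zero.
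\item[(B)] (Fr\o yshov \cite{Fr}.) The operator $v^2-16$ is nilpotent on $I(Y_0)$.
\end{itemize}

Fr\o yshov's operator evaluates the first Pontryagin class of the base point bundle on 4-dimensional spaces of trajectories. Trivializing that bundle from either end identifies his operator with $\pm2v$. All that will matter is that the number 16 is the same for every $Y_0$.

\subsection{Lipschitz cobordisms}

We consider cobordisms of two types.
\begin{itemize}
\item Type S: the trace of a $(-1)$-surgery on a knot in a ZHS.
\item Type L: an oriented Lipschitz homology cobordism from $Y$ to $S^3$ or from $S^3$ to $Y$, which is a smooth product near its boundary.
\end{itemize}
In either case fix smooth collars $[0,3]\times\partial W$ with product metrics, put $T=(0,2)\times\partial W$, and attach cylindrical ends. A smooth structure on an open subset is \textit{compatible} if its charts are locally bi-Lipschitz.

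\begin{lemma}\label{U}
A cobordism of Type L contains a connected open set $U$ with a compatible smooth structure, which includes the collars, such that $\pi_1(U)\to\pi_1(W)$ is onto.
\end{lemma}

\proof Take a path joining the two collars, and loops generating $\pi_1(W)$ which begin and end on a collar. Divide them into arcs each lying in an oriented chart. By the Lipschitz annulus theorem, which holds in every dimension \cite{S1,TV}, we can alter consecutive charts so that they agree near the point where their arcs meet. Make each arc smooth in its chart. By general position make the arcs disjoint except at these points. Let $U$ be the union of the collars and a thin neighbourhood of the arcs. \qed

We include the ends in $U$, and shrink $U$ so that it is bounded by a smooth hypersurface $\Gamma_0$. Give $U$ a metric which is smooth up to $\Gamma_0$. Cover $W\setminus U$ by the interiors of finitely many closed balls $B_1,\dots,B_m$, each round in some chart, and let $\Gamma_i=\partial B_i$. At a point outside $U$ use the Euclidean metric of the last ball which contains it. The resulting metric on $W$ is measurable, and in each chart it is comparable with the Euclidean one.

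We choose the radii so that no two of $\Gamma_0,\dots,\Gamma_m$ share a relatively open subset. This is possible because concentric spheres are disjoint, so only countably many radii are excluded at each step.

Fix $p>2$ close to 2 and put $q=4p/(4-p)>4$. Over the compact part of $W$ we use connection forms $a\in L^q$ with $da\in L^p$, and gauge transformations in $L^q_1$. These classes are preserved by bi-Lipschitz maps. Over the ends we use the usual weighted norms.

Unique continuation can fail for measurable metrics. Our metric was chosen to avoid this.

\begin{lemma}\label{ucp}
Let $A$ be a connection of the above class. Let $\omega$ be a self-dual 2-form with values in the adjoint bundle, locally in $L^{p/(p-1)}$, with $d_A\omega=0$. If $\omega=0$ on $U$ then $\omega=0$.
\end{lemma}

\proof First suppose that on a connected open subset of a chart $\omega$ is self-dual for the Euclidean metric. In a local Euclidean Coulomb gauge $A\in L^p_1$. Elliptic regularity gives $\omega\in L^p_2$, and the Weitzenb\"ock formula gives
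\[
|\Delta\omega|\le C(|A|^2+|F_A|)|\omega|+C|A||\nabla\omega|.
\]
The two coefficients are locally in $L^2$ and $L^4$ respectively. Wolff \cite{Wo} proved that in $\R^4$ a solution of such an inequality which vanishes on an open set vanishes identically. (His argument applies equally to vector valued functions.)

Let $\Gamma=\bigcup\Gamma_i$. It follows that on each component of $W\setminus\Gamma$ the form $\omega$ vanishes either identically or on no open set. Let $O$ and $O'$ be the unions of the components of the first and second kinds, and suppose $O'$ is not empty. Then $\overline O\cap\overline{O'}$ separates $W$, so it has topological dimension at least 3. It lies in $\Gamma$. Hence it contains an open subset of some $\Gamma_i$ \cite[Chapters III, IV]{HW}.

By the choice of radii this subset has a point $x$ lying on no other $\Gamma_j$. Near $x$ one side of $\Gamma_i$ is in $O$. The other is in $O'$, and carries the Euclidean metric of a chart containing $x$. Since $\omega=0$ on the first side, $\omega$ is self-dual for this Euclidean metric on a whole neighbourhood of $x$. The equation $d_A\omega=0$ involves no metric. So the first paragraph shows that $\omega=0$ near $x$, a contradiction. \qed

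Besides the perturbations on the ends, we use small holonomy perturbations in the interior. They are supported in the part of $U$ beyond $T$, and vanish on connections which are reducible or close to $\theta$ there. No perturbation is supported in $T$.

\begin{prop}\label{package}
Let $W$ be of Type L. For a generic small perturbation the following statements, which are standard for smooth cobordisms, hold.
\begin{itemize}
\item[\rm(a)] The deformation complexes are Fredholm with the usual indices. Sequences of solutions of bounded energy have subsequences which converge up to breaking and bubbling.
\item[\rm(b)] Moduli spaces with an irreducible limit are regular. The only solution with trivial limits and charge $\le0$ is $\theta$, and it is unobstructed.
\item[\rm(c)] The gluing theorems along the ends hold. So does the theorem describing concentrated instantons grafted onto $\theta$ at points of $T$.
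\end{itemize}
\end{prop}

\proof In a chart the linearized equation has principal part $d^+-m\,d^-$, where $d^\pm$ are Euclidean and $\|m\|_\infty<1$. The singular integral operator taking $d^+b$ to $d^-b$ is an isometry of $L^2$, so its norm on $L^p$ is close to 1. Therefore $d^+-m\,d^-$ has a local right inverse $L^p\to L^p_1$, and
\[
\|db\|_{L^p}\le C\|(d^+-m\,d^-)b\|_{L^p}
\]
for compactly supported $b$. On this basis Donaldson-Sullivan \cite{DS} construct parametrices for the deformation complex and slices for the gauge action. They also prove the small energy estimate and the removal of singularities, which give Uhlenbeck's compactness theorem. The estimates involved are local.

Our ends are smooth cylinders. Patching their parametrices with the local ones shows that the complexes are Fredholm and satisfy excision. Combining local compactness with the convergence theory on the ends \cite{D3} gives the compactness statement. At $\theta$ the cokernel consists of closed self-dual $L^2$ forms. These are exact as $H^2(W)=0$, so they have zero norm. Also $H^1(W)=0$. Thus $\theta$ is isolated and unobstructed. Any connection is homotopic to one which is trivial off the ends, so excision gives the usual indices. This proves (a).

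A solution with an irreducible limit is irreducible on the smooth connected set $U$. The usual argument \cite{D2,ME} shows that an element of the cokernel which is orthogonal to all variations of the perturbation vanishes on $U$. By Lemma~\ref{ucp} it is zero, and Sard's theorem gives regularity. A solution with trivial limits and charge $\le0$ is close to a flat connection. If the latter is $\theta$, so is the solution. Otherwise it is irreducible on $U$, by Lemma~\ref{U} and $H_1(W)=0$. The solution is then regular of negative index, which is impossible. This proves (b).

The gluing constructions in (c) (\cite[Chapter 4]{D3}, \cite{T1}, \cite[Chapter 7]{DK}) cut and paste only on a neck or a ball in the smooth region. Their decay estimates take place there too. From the rest of $W$ they require a slice, a bounded right inverse, the estimate $\|a\wedge a\|_{L^p}\le C\|a\|_{L^q}^2$, and strong convergence away from the bubbles. These are supplied by (a), (b) and H\"older's inequality. \qed

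Orientations are provided in \S\ref{orient}. The 0- and 1-dimensional moduli spaces now give (\ref{rel2}) as in the smooth case. Since $C(S^3)=0$ this reads
\begin{equation}\label{exact}
\delta_1=-\Delta_1d\ \text{ for }W\colon Y\to S^3,\qquad
\delta_2=d\Delta_2\ \text{ for }W\colon S^3\to Y.
\end{equation}
In the first case $\tilde\lambda$ is defined, with only the entries $\Delta_1$ and 1 present. Apart from the second equation in (\ref{exact}), we shall only use Type L cobordisms $W\colon Y\to S^3$.

\subsection{The charge one moduli space}

Let $W\colon Y\to Y'$ be of either type. Let $M$ be the moduli space of charge one solutions with trivial limits, which has dimension 5. Let $Z(Y)$ be the corresponding space on $\R\times Y$ modulo translation, with the broken trajectories added. It has dimension 4. The fibre of the adjoint bundle at the incoming end defines an $SO(3)$-bundle $E$ over the irreducible part of each space.

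Counting indices shows that a sequence can leave $M$ in only three ways.
\begin{itemize}
\item It breaks at irreducible critical points.
\item The whole charge slides down an end, leaving $\theta$ on $W$. This gives faces $Z(Y)$ and $Z(Y')$.
\item The whole charge concentrates at a point, leaving $\theta$.
\end{itemize}
We add the first two kinds of limit as boundary faces, and call the third the \textit{open end}. The space $Z(Y)$ has a similar open end. For Type S there is one reducible solution in $M$, and we remove a cone on $\C P^2$ around it. For Type L there is none.

A solution far out in the open end has a centre and a scale. Suppose that the centre $y$ lies in the smooth region. After rescaling the solution is close to the standard instanton on $T_yW$; the perturbing terms are uniformly bounded and disappear in the limit. It has small energy on each intermediate annulus and is close to $\theta$ elsewhere. Away from the core of the instanton the bundle is therefore trivial, in a way unique up to homotopy. The fibre at infinity of the standard adjoint bundle is $\Lambda^+_y$. Hence on this part of the open end
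\begin{equation}\label{lambda}
E\cong\text{the pull-back of $\Lambda^+$ by the centre map}.
\end{equation}
In particular the framings $\varphi,\varphi'$ trivialize $E$ where the centre lies in a collar or an end. If the centre lies in $T$, away from its boundary, the perturbations vanish. There the centre and scale are coordinates on $M$, by Proposition~\ref{package}(c).

Let $W_0\subset W$ be the compact part bounded by $\{1\}\times\partial W$. Choose a smooth positive function $\rho$ on $M$ which tends to zero exactly at the open end, and equals the scale near $\{1\}\times\partial W$. For a small regular value $\epsilon$ put
\[
N=\{A\in M:\ \rho(A)=\epsilon,\ \text{the centre of $A$ lies in }W_0\}.
\]
This is a compact smooth 4-manifold with boundary $-Y\sqcup Y'$. We orient $M$ so that near its boundary $N$ has the orientation of $W$.

We have spoken as though $M$ were regular. It is so near the broken faces and over $T$, by gluing. Only a compact part of the remainder will be used. On it we obtain regularity by a small finite rank perturbation of the Fredholm section, as in \cite{DS}. This affects none of the preceding description.

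\section{The Counter-term and the Main Theorems}\label{definition}

\subsection{The counter-term}

By the signature theorem and additivity there is a number $e(\varphi)$ such that
\begin{equation}\label{defect}
p_1(\Lambda^+X,\varphi)=2\chi(X)+3\sigma(X)+e(\varphi)
\end{equation}
for every compact smooth $X$ with boundary $Y$. An incoming boundary component contributes $-e(\varphi)$ instead. Using the trivializations of $E$ over $\partial N$, define
\begin{equation}\label{nu}
\nu(W)=p_1(E)[N]-e(\varphi')+e(\varphi).
\end{equation}
If $W$ is smooth, the centre map $N\to W_0$ has degree one, and (\ref{lambda}) gives $\nu(W)=2\chi(W)+3\sigma(W)$. Thus $\nu(W)=-1$ for Type S. For Type L we have no such local formula.

Over $\Mb(\theta,\alpha)$, parallel transport of the frame of $\alpha$ trivializes $E$. Extend the deformation of the holonomy maps to these trivializations. We obtain trivializations $t_\alpha$ of the $SU(3)$-bundle $E\otimes\C$ such that
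\begin{equation}\label{triv}
t_\beta=t_\alpha H_{\alpha\beta}\quad\text{on }\Mb(\theta,\alpha)\times\Mb(\alpha,\beta).
\end{equation}
The boundary of $Z(Y)$ is the union of the faces $\Mb(\theta,\alpha)\times\Mb(\alpha,\theta)$. Where two faces meet, the middle factor $\Mb(\alpha,\beta)$ has dimension at most 2, so $H_{\alpha\beta}=1$. Hence the $t_\alpha$ trivialize $E\otimes\C$ over the boundary. The framing $\varphi$ trivializes it over the open end. The class $p_1(E)=-c_2(E\otimes\C)$ therefore has a relative value on $Z(Y)$. Define
\[
r(Y)=p_1(E)[Z(Y)]+e(\varphi),\qquad s(Y)=\Str\bigl(v^2\colon C(Y)\to C(Y)\bigr),
\]
where $\Str$ is the supertrace. Both numbers depend on the auxiliary choices made on $Y$.

\subsection{The boundary formula}

Form the mapping cone of $\tilde\lambda$. Its irreducible part is $C(Y)\oplus C(Y')$, with the parity of the second summand reversed. Its reducible part is $\Q\theta\oplus\Q\theta'$. The operators corresponding to $d,v,\delta_1,\delta_2$ are
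\begin{gather*}
D=\begin{pmatrix}d&0\\ \lambda&-d'\end{pmatrix},\qquad
V=\begin{pmatrix}v&0\\ -\psi&v'\end{pmatrix},\\
P_1=\begin{pmatrix}\delta_1&0\\ \Delta_1&-\delta_1'\end{pmatrix},\qquad
P_2=\begin{pmatrix}\delta_2&0\\ -\Delta_2&\delta_2'\end{pmatrix}.
\end{gather*}
Let $j\theta=\theta'$, $k\theta'=\theta$ and $j\theta'=k\theta=0$. Equations (\ref{rel1})--(\ref{rel3}) become
\[
P_1D=-jP_1,\qquad DP_2=P_2j,\qquad VD-DV=-P_2P_1.
\]
Since $jk+kj=1$, the operator
\[
\V=V-P_2kP_1
\]
commutes with $D$. Put
\[
c(W)={\rm tr}(kP_1VP_2)=\Delta_1v\delta_2+\delta_1'\psi\delta_2+\delta_1'v'\Delta_2 .
\]
The chain $P_2\theta$ is even, and $kP_1P_2k=0$ for reasons of degree. Therefore
\begin{equation}\label{trace}
\Str(\V^2)=s(Y)-s(Y')-2c(W).
\end{equation}

\begin{prop}\label{boundary}
There is a universal constant $\kappa=\pm2$ such that
\begin{align*}
r(Y')-r(Y)&=\kappa\,c(W)&&\text{for Type S},\\
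r(S^3)-r(Y)+\nu(W)&=\kappa\,c(W)&&\text{for Type L}.
\end{align*}
\end{prop}

\proof Remove from $M$ the solutions with $\rho<\epsilon$ and centre in $W_0$. Over what is left of the open end $E$ is trivialized by the framings. Relative to this trivialization, $p_1(E)$ vanishes on the boundary of the remaining 5-manifold. We add up the contributions to this boundary, leaving the signs to \S\ref{signs}.

The slice $N$ and the faces $Z(Y')$ and $-Z(Y)$ together contribute $\nu(W)+r(Y')-r(Y)$. For Type S the link of the reducible contributes $+1$, since there $E={\cal O}(1)\oplus\R$. This cancels $\nu(W)=-1$.

The remaining faces consist of chains $\theta\to a\to\theta'$, with $a$ an irreducible critical point on $Y$ or $Y'$. For Type S extend the choice of the $t_a$ to the moduli spaces over $W$, subject to (\ref{triv}). For Type L only $a$ on $Y$ occurs, and no extension is needed. On the face belonging to $a$, the bundle $E\otimes\C$ is trivialized by $t_a$. This agrees with the trivializations used to define $r(Y)$ and $r(Y')$.

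Two such faces meet along the chains $\theta\to a\to b\to\theta'$. These form a 3-dimensional corner with transition function $H_{ab}$. The transition function is 1 unless the three factors have dimensions $0,3,0$. So the total contribution of these faces is, up to a universal sign, the sum over $a,b$ of
\[
\#(\theta\to a)\cdot\deg H_{ab}\cdot\#(b\to\theta').
\]
This sum is $2\,{\rm tr}(kP_1VP_2)=2c(W)$. \qed

\subsection{The Main Theorems}

The counter-term is determined by the following formula. Recall that $\chi(I(Y))$ is, up to sign, twice Casson's invariant.

\begin{theorem}\label{casson}
Suppose that $\delta_1$ vanishes on the cycles of $C(Y)$. Then
\[
r(Y)-r(S^3)=\frac\kappa2\bigl(16\,\chi(I(Y))-s(Y)\bigr).
\]
If in addition $\delta_2$ is a boundary, then $v^2-16$ is nilpotent on $I(Y)$.
\end{theorem}

The last assertion is Fr\o yshov's \cite{Fr}. We include it because the proof gives it in our model for $v$. The main results of this article are the next two theorems.

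\begin{theorem}\label{main}
Let $Y$ be an integral homology 3-sphere which bounds a compact Lipschitz 4-manifold with the integral homology of a point. Then $\mu(Y)=0$.
\end{theorem}

\begin{theorem}\label{closed}
Let $X$ be a closed connected oriented Lipschitz 4-manifold. Suppose that $X\setminus K$ has a compatible smooth structure, where $K$ is a closed set of zero 2-dimensional Hausdorff measure. Then the Kirby-Siebenmann invariant of $X$ is zero. In particular, if $X$ is spin then $\sigma(X)\equiv0\bmod16$.
\end{theorem}

\section{Proofs of the Theorems}\label{proof-main}

\subsection{The Main Argument}

We prove Theorem~\ref{main}. A Lipschitz 3-manifold is bi-Lipschitz equivalent to a smooth one \cite{S1,TV}. So we may attach a smooth collar to the homology ball. Removing a smooth ball from this collar and choosing the orientation, we obtain a cobordism $W\colon Y\to S^3$ of Type L. We need two facts about its slice $N$.

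\begin{claim}\label{claim1}
$\nu(W)=0$.
\end{claim}

\begin{claim}\label{claim2}
$N$ is spin, and $w_2(E)=0$ on $N$.
\end{claim}

These are proved in \S\ref{pf-claim1} and \S\ref{pf-claim2}. Let $X$ be a smooth simply connected spin 4-manifold with boundary $Y$. Put $b=b_2(X)$ and $\sigma=\sigma(X)$, so that $\mu(Y)=\sigma/8\bmod2$. Form the closed manifolds
\[
Q=X\cup W_0\cup B^4,\qquad P=X\cup N\cup B^4.
\]
The first has $H_1=H_3=0$, and its intersection form is that of $X$. The second is smooth, and it is spin by Claim~\ref{claim2}, because the pieces are glued along homology spheres.

The manifold $P$ parameterizes charge one connections on $Q$. A point of $N$ is a connection which is close to $\theta$ on $\{\frac12\}\times\partial W$. We cut it off there and extend it trivially. To a point of $X$ or $B^4$ we assign the standard instanton of scale $\epsilon$ centred at that point, grafted onto $\theta$. Over $\partial N$ the two prescriptions agree up to a small deformation. We obtain an $SO(3)$-bundle ${\bf A}$ over $P\times Q$.

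By (\ref{lambda}), $E$ extends over $P$ as $\Lambda^+$ on $X$ and $B^4$. Equations (\ref{defect}), (\ref{nu}) and Claim~\ref{claim1} give
\begin{equation}\label{p1E}
p_1(E)[P]=2\chi(X)+3\sigma+2\chi(B^4)=2b+3\sigma+4.
\end{equation}
Let $X^\circ$ be $X$ with a collar removed. Over $P\times X^\circ$ the bundle ${\bf A}$ is the pull-back of $E$, except near the diagonal of $X^\circ$, where an instanton has been inserted. Now $w_2(E)=0$ on $P$ by Claim~\ref{claim2}, and $H^1(Q;\Z/2)=0$. So $w_2({\bf A})=0$ and ${\bf A}$ lifts to an $SU(2)$-bundle ${\bf E}$. Over $P\times X^\circ$,
\[
c_2({\bf E})=-\tfrac14p_1(E)+{\rm PD}[\text{diagonal}].
\]
All the homology of $Q$ below degree 4 is carried by $X^\circ$. Therefore
\[
c_2({\bf E})=n\,[P]^*\otimes1+\sum_{i=1}^b{\rm PD}(a_i)\otimes a^i+1\otimes[Q]^*,
\]
where $\{a_i\}$ is a basis of $H_2(X)$, $\{a^i\}$ is the dual basis of $H^2(Q)$, and by (\ref{p1E})
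\[
n=1-\tfrac14p_1(E)[P]=-\tfrac14(2b+3\sigma).
\]
The matrices $(a_i\cdot a_j)$ and $(a^i\cdot a^j)$ are inverse to each other. Hence
\begin{equation}\label{square}
c_2({\bf E})^2[P\times Q]=2n+b=-\tfrac32\sigma.
\end{equation}

Stably $Q$ consists of 2-cells and one 4-cell. The attaching map is detected by $Sq^2$, which is zero since the form is even. So there is a stable map $S^4\to Q$ of degree one. Pull back the quaternionic bundle ${\bf E}$ by this map and apply Bott periodicity. We obtain a class
\[
\xi\in\widetilde{KSp}(P_+\wedge S^4)\cong KO(P),\qquad
{\rm ch}(\xi\otimes\C)=\pm\,{\rm ch}({\bf E})/[Q].
\]
Since ${\rm ch}({\bf E})=2-c_2+\frac1{12}c_2^2$, equation (\ref{square}) gives
\[
p_1(\xi)[P]=\pm\frac{\sigma}{8}.
\]
On the other hand $p_1(\xi)\equiv w_2(\xi)^2\bmod 2$, and squares vanish mod 2 on the spin 4-manifold $P$. Thus $\sigma/8$ is even. Given the claims, Theorem~\ref{main} is proved. \qed

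\subsection{Proof of Claim~\ref{claim1}}\label{pf-claim1}

Apply (\ref{exact}) to $W$ and to $W$ with its orientation reversed. We find that $\delta_1$ vanishes on cycles and that $\delta_2$ is a boundary. So both parts of Theorem~\ref{casson} apply.

The irreducible part of the cone of $W$ is $C(Y)$, and $\V=v-\delta_2\Delta_1$. As $\delta_2$ is a boundary, $\V$ induces $v$ on $I(Y)$. The supertrace of a chain map can be computed on homology. Hence $\Str(\V^2)=16\chi(I(Y))$, and (\ref{trace}) gives
\[
2c(W)=s(Y)-16\chi(I(Y)).
\]
By Theorem~\ref{casson} this says that $r(Y)-r(S^3)=-\kappa\,c(W)$. Proposition~\ref{boundary} now gives $\nu(W)=0$. \qed

\subsection{Proof of Theorem~\ref{casson}}

Suppose $\delta_1$ vanishes on cycles. By (\ref{rel1}), $v$ takes cycles to cycles, and takes boundaries to boundaries modulo $\delta_2$. So $v$ acts on the quotient $J(Y)$ of $I(Y)$ by the span of the cycles $v^i\delta_2$, $i\ge0$.

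\begin{lemma}\label{step}
Let $W\colon Y\to Y'$ be of Type S, and suppose that $\delta_1'$ vanishes on cycles. Then so does $\delta_1$, and
\begin{itemize}
\item[\rm(a)] $\V^2-16$ is nilpotent on the homology of $D$;
\item[\rm(b)] $v^2-16$ is nilpotent on $J(Y)$ if and only if $v'^2-16$ is nilpotent on $J(Y')$.
\end{itemize}
\end{lemma}

The lemma is proved below. Present $Y$ by surgery on an algebraically split link in $S^3$ with framings $\pm1$. Let $Y''$ be the result of doing only the $+1$ surgeries. The inverse of a $+1$ surgery is a $-1$ surgery. So there are chains of Type S cobordisms from $Y''$ to $Y$ and from $Y''$ to $S^3$. Working backwards from $Y$ and from $S^3$, we see that Lemma~\ref{step} applies to every cobordism in both chains.

Let $W\colon Y_1\to Y_2$ be one of them. By part (a),
\[
\Str(\V^2)=16\bigl(\chi(I(Y_1))-\chi(I(Y_2))\bigr).
\]
Together with (\ref{trace}) and Proposition~\ref{boundary}, this shows that
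\[
r+\frac\kappa2\bigl(s-16\chi(I)\bigr)
\]
has the same value on $Y_1$ and $Y_2$. It therefore has the same value on $Y$ and $S^3$, which is the formula.

By part (b) and $J(S^3)=0$, the operator $v^2-16$ is nilpotent on $J(Y)$. If $\delta_2$ is a boundary then $J(Y)=I(Y)$. \qed

\proofof{Lemma~\ref{step}} The first assertion follows from (\ref{rel2}). Write $\lambda_*$ for the map $I(Y)\to I(Y')$. There is an exact sequence
\[
0\to\coker\lambda_*\to H(D)\to\ker\lambda_*\to0.
\]
If $z'$ is a cycle on $Y'$ then $\delta_1'z'=0$, so $\V(0,z')=(0,v'z')$. Thus $\V$ preserves $\coker\lambda_*$ and acts on it by $v'$. By (A), $G$ embeds $\coker\lambda_*$ in $I(Y_0)$. Relation (\ref{rel3}) for $G$ and the vanishing of $\delta_1'$ on cycles show that this embedding commutes with $v$. By (B), $\V^2-16$ is nilpotent on $\coker\lambda_*$.

Now consider $\ker\lambda_*$, which is the image of $F$. Let $\Delta_F$ count the isolated instantons with limit $\theta$ on the cobordism $Y_0\to Y$. The first column of the composite map from $Y_0$ to $Y'$ contains the entries $\lambda F$ and $\Delta_1F+\Delta_F$.

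Stretch the composite cobordism along the boundary of a neighbourhood of the $(-1)$-sphere in (A). Every solution on $\overline{\C P}{}^2$ with $w_2\neq0$ has index at least $-1$. Every solution on the other side is irreducible and has index at least $0$. Gluing adds 3 to the index. So for the stretched metric the 0-dimensional moduli spaces are empty. The chain homotopy to this metric provides maps $K$ and $h$ with
\[
\lambda F=d'K+Kd,\qquad \Delta_1F+\Delta_F=\delta_1'K+hd.
\]
If $w$ is a cycle on $Y_0$, then $(Fw,Kw)$ is a $D$-cycle. The first component of $\V(Fw,Kw)$ is
\[
vFw-\delta_2(\Delta_1Fw-\delta_1'Kw)=vFw+\delta_2\Delta_Fw.
\]
By (\ref{rel3}) for $F$, this is homologous to $Fvw$. So $F$ maps $I(Y_0)$ onto $\ker\lambda_*$, and carries $v$ to the operator induced by $\V$. By (B), $\V^2-16$ is nilpotent on $\ker\lambda_*$. This proves (a).

On cycles, and modulo boundaries, (\ref{rel2}) and (\ref{rel3}) give $\lambda\delta_2=\delta_2'$ and $\lambda v=v'\lambda+\delta_2'\Delta_1$. By induction $\lambda_*$ maps the span of the $v^i\delta_2$ onto the span of the $v'^i\delta_2'$. It therefore induces a map $J(Y)\to J(Y')$ which commutes with $v$. The kernel and cokernel of this map are quotients of $\ker\lambda_*$ and $\coker\lambda_*$. On them $v$ is the operator induced by $\V$. So (b) follows from (a). \qed

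\subsection{Proof of Theorem~\ref{closed}}

Let $f$ be a Lipschitz map of a 2-disc into a chart. The translations which make $f$ meet $K$ form a Lipschitz image of a subset of $K\times D^2$, and so have Lebesgue measure zero. Working chart by chart, we can therefore move any map of a 2-complex off $K$. In particular $X\setminus K$ is connected and carries $\pi_1(X)$.

Kill $\pi_1(X)$ by surgery on smooth circles in $X\setminus K$. This preserves the hypotheses. It also preserves the Kirby-Siebenmann invariant, which is a bordism invariant. Then remove a smooth open ball disjoint from $K$, and call the result $X_0$.

As $X_0$ is simply connected, a basis of $H_2(X_0,\partial X_0)$ is represented by discs. Move them off $K$ and make them smoothly immersed. Remove their intersections and double points by pushing them along the discs and off the boundary. Let $B$ be the complement of open tubular neighbourhoods of the resulting disjoint discs. The discs are the cocores of 2-handles attached to $B$, so there is an exact sequence
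\[
0\to H_2(B)\to H_2(X_0)\to\Z^{b_2(X_0)}\to H_1(B)\to0.
\]
The middle map is intersection with the discs, and is an isomorphism by duality. Also $H_3(B)=H_3(X_0)=0$. So $B$ is a Lipschitz homology ball containing $K$, and the rest of $X$ is smooth.

The Kirby-Siebenmann invariant of $X$ is thus that of $B$, which equals $\mu(\partial B)$ \cite[\S10.2]{FQ}. It is zero by Theorem~\ref{main}. For a closed spin manifold the invariant is $\sigma/8\bmod2$. \qed

\section{Orientation and Spin Structures}\label{orient}

\subsection{Reduction to the 4-sphere}\label{reduction}

Let $W$ be of Type L. Let $W^\bullet$ be $W$ with each boundary component collapsed to a point. Consider the connections on $W$ of a given charge, with trivial limits and framed at the incoming end, modulo gauge. They have the weak homotopy type of a component of the space of based maps $W^\bullet\to BSU(2)$.

Collapsing the complement of a smooth ball in $U$ gives a homology equivalence $W^\bullet\to S^4$, and $BSU(2)$ is simply connected. So grafting framed connections from $S^4$ into this ball is a weak homotopy equivalence. It is also $SO(3)$-equivariant. Hence any compact family of irreducible connections on $W$ can be deformed, carrying $E$ along, to a family grafted from $S^4$. Outside the ball the deformed family is the trivial connection with fibre $E$. By excision,
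\begin{equation}\label{excision}
{\rm ind}_W={\rm ind}_{S^4}+l\,E
\end{equation}
in the real $K$-theory of the family, for some integer $l$. Here ${\rm ind}$ is the index bundle of the deformation complex.

In particular the determinant lines over $W$ are trivial, and are oriented by excision from the connection $\theta$. Gluing on a fixed connection over a cylinder extends this to irreducible limits, as in \cite[\S5.4]{D3}. The orientations are thus obtained by the same rule as on a smooth homology cobordism, and have the same behaviour under gluing.

\subsection{Proof of Claim~\ref{claim2}}\label{pf-claim2}

We have $TN\oplus\R={\rm ind}_W$ stably. By (\ref{excision}) it is enough to prove that $w_2(E)=0$ and that $w_1$ and $w_2$ of ${\rm ind}_{S^4}$ vanish, for any compact family of charge one connections on $S^4$. Spin structures on smooth instanton moduli spaces were studied by Ohta \cite{O}; we give the short argument needed here.

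The Dirac operator on $S^4$ coupled to an $SU(2)$-bundle is a real operator, and in charge one its index is odd. So the gauge transformation $-1$ acts as $-1$ on its determinant line. The tensor product of this line with the fibre of the $SU(2)$-bundle at the base point therefore descends to the family. It is an $SU(2)$-lift of $E$, and so $w_2(E)=0$.

The anti-self-duality operator has the symbol of the Dirac operator twisted by the spinor bundle $S^+$ and the adjoint bundle. Off the base point $S^+$ is the trivial quaternionic line bundle. By excision, replacing $S^+$ by $\qu$ changes the index by a multiple of $E$. The resulting operator is quaternionic linear, so its index has $w_1=w_2=0$. The same is then true of ${\rm ind}_{S^4}$. \qed

Note that the Dirac operator has been used only on the model $S^4$.

\subsection{Signs in the boundary formula}\label{signs}

Three signs were used in Proposition~\ref{boundary}.

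\textit{The faces $Z(Y)$ and $Z(Y')$.} Orient these and $M$ by determinant lines. The orientation induced on the collar of concentrated instantons differs from that of the underlying manifold by a universal sign \cite{D2}. Reversing all the orientations if necessary, we obtain our convention for $N$. Compatibility with gluing then makes the two faces appear as $Z(Y')-Z(Y)$, where $Z(Y)$ is oriented so that its open end is $-Y$.

\textit{The reducible.} Donaldson \cite{D2} compares the orientation of the link of a reducible with that of the collar. The comparison is made by excision, and gives the same sign for every cobordism of Type S. So the link contributes a universal number $\eta=\pm1$. For the unknot in $S^3$ there are no broken faces and $r(Y')=r(Y)$. The boundary formula then reads $\nu(W)+\eta=0$, whence $\eta=+1$.

\textit{The corners.} Orient the framed moduli spaces as in \cite{ME}. The boundary of each is a sum of fibre products, with signs depending only on the dimensions of the factors. After the sign changes made in forming a mapping cone, the spaces over $Y$, $W$ and $Y'$ together satisfy a single formula of this kind. The entries of $D$, $V$, $P_1$ and $P_2$ are the counts and degrees for this combined system. So the sign of a corner with factors of dimensions $0,3,0$ does not depend on which factor lies over $W$. The corners therefore add up to a universal multiple of ${\rm tr}(kP_1VP_2)$. By \S\ref{reduction} the multiple is the same for Types S and L.

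\end{document}
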